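\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{surfthm}{Theorem \ref{Surfaces}}
\newtheorem*{rcthm}{Theorem \ref{AllDim}}
\newtheorem*{hensthm}{Theorem \ref{Hensel}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\car}{\operatorname{char}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\title{Rationally connected varieties over quasi-finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
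\maketitle

\begin{abstract}
Over a quasi-finite field, every geometrically rational surface has a
zero-cycle of degree $1$, and every smooth cubic surface has a rational
point. In characteristic $0$, the first statement extends to rationally
connected varieties of any dimension, under a condition on residue fields
which all algebraic extensions of $\Q$ satisfy. The proofs construct a
henselian valuation from a variety without rational points, and then use
Euler characteristics and the theory of tame fields.
\end{abstract}

{\em Keywords}: zero-cycles, quasi-finite fields, rationally connected
varieties, henselian valuations, Euler characteristic.

Mathematics Subject Classification: 14G05, 14M22, 12J10, 14J26.

\section{Introduction}

Let $F$ be a quasi-finite field, that is, a perfect field with absolute
Galois group $\hat\Z$. Three kinds of such fields are well understood:
\begin{itemize}
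\item[(1)] finite fields;
\item[(2)] the fields $k((t))$, with $k$ algebraically closed of
characteristic $0$;
\item[(3)] those which are pseudo-algebraically closed (PAC).
\end{itemize}
Over each of them, a smooth projective separably rationally connected
variety has a rational point. This is a theorem of Esnault \cite{Esnault}
in case (1), a consequence of the theorem of Graber, Harris and Starr
\cite{GHS} in case (2), and a matter of definition in case (3).

The Galois group alone does not account for these results, for Ax
\cite{Ax1,Ax2} found quasi-finite fields which are not $C_1$. His
hypersurfaces do have zero-cycles of degree $1$. Over fields which are only
assumed to have cohomological dimension $1$, even these may fail to exist,
contrary to a conjecture of Kato and Kuzumaki \cite{KK}. There are
counterexamples among del Pezzo surfaces of degree $2$, $3$ and $4$
\cite{CTM}, and among hypersurfaces of prime degree $p\geq5$ in $\PP^p$
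\cite{CT05}. Those fields are unions of towers of function fields, and the
construction puts no bound on the size of the Galois group. It leaves open
whether a rationally connected variety over a \emph{quasi-finite} field
always has a zero-cycle of degree $1$. As far as we know, this was not
decided even for cubic surfaces.

We settle the question for surfaces, in every characteristic.

\begin{thm}\label{Surfaces}
Let $F$ be a perfect field whose absolute Galois group is procyclic and
torsion-free. Every smooth projective geometrically rational surface over
$F$ has a zero-cycle of degree $1$.

In particular, every smooth cubic surface over $F$ has a rational point.
\end{thm}

The question can be treated one prime at a time. For a prime $p$, call
\emph{$\Z_p$-field} a perfect field with absolute Galois group $\Z_p$. Call
a field \emph{henselian} if it has a nontrivial henselian valuation, of any
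rank. The \emph{canonical residue field} of a field is the residue field of
its canonical henselian valuation (\cite{EP}, \S4.4); for a non-henselian
field it is the field itself.

\begin{thm}\label{AllDim}
Let $F$ be a $\Z_p$-field of characteristic $0$. Suppose that its canonical
residue field has characteristic $0$ or $p$, or is PAC. Then every smooth
projective rationally connected variety over $F$ has a rational point.
\end{thm}

\begin{cor}\label{Arithmetic}
Let $F$ be a field of characteristic $0$ whose absolute Galois group is
procyclic and torsion-free. Suppose that every residue field of positive
characteristic of a valuation of $F$ is finite or PAC, as is the case if
$F$ is algebraic over $\Q$. Then every smooth projective rationally
connected variety over $F$, and every hypersurface of degree $d\leq n$ in
$\PP^n_F$, has a zero-cycle of degree $1$. If the Galois group is $\Z_p$,
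then $F$ is $C_1$.
\end{cor}

In dimension at least $3$ our answer is thus incomplete. In characteristic
$0$, a counterexample would require a $\Z_p$-field of characteristic
$\ell\neq0,p$ which is neither henselian nor PAC. We know of no such field,
but we cannot rule them out.

Both theorems rest on the following one.

\begin{thm}\label{Hensel}
Let $F$ be a $\Z_p$-field of characteristic different from $p$. If some
smooth projective separably rationally connected variety over $F$ has no
rational point, then $F$ is henselian.
\end{thm}

For \emph{almost all} $\sigma\in\operatorname{Gal}(\bar\Q/\Q)$ the fixed
field of $\sigma$ is PAC by a theorem of Jarden (see \cite{FJ}), hence
$C_1$ by a theorem of Koll\'ar \cite{KollarAx}. Corollary \ref{Arithmetic}
applies to \emph{every} $\sigma$ whose fixed field is not formally real. On
the other hand, Chipchakov \cite{Chip} has shown that an algebraic
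extension of $\Q$ of cohomological dimension $1$ need not be $C_1$.

\medskip

Theorem \ref{Hensel} is proved in Section 3. We deform maps from reducible
curves, as Koll\'ar does in \cite{KollarLocal}, to obtain a property of the
\'etale-open topology of Johnson, Tran, Walsberg and Ye \cite{JTWY}. The
passage from this property to a valuation on a saturated extension follows
Prestel and Ziegler \cite{PZ}. Henselian fields are treated in Section 4.
There we use Euler characteristics modulo $p$, as in \cite{CTM}, \S5, and in
the work of Esnault, Levine and Wittenberg \cite{ELW}. The method of lifting
points by Kuhlmann's theorem on tame fields, combined with the theorem of
Hogadi and Xu \cite{HX}, is that of Kartas \cite{Kartas}. The proofs are
completed in Section 5.

\section{Fields with Galois group $\Z_p$}

Let $F$ be a $\Z_p$-field and $F_m$ its extension of degree $p^m$. We use
the following facts without comment.

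Each $F_m$ is a $\Z_p$-field, and so is each elementary extension of $F$.
The field $F$ is not formally real and has trivial Brauer group. An
$F$-variety with a zero-cycle of degree prime to $p$ has a rational point.
Since its Galois group is pro-$p$, the field $F$ is \emph{large}: a smooth
curve with a rational point has infinitely many \cite{Jarden}. If
$\car F\neq p$, then $F$ contains the $p$-th roots of unity,
$F^\times/F^{\times p}$ has order $p$, and every element of $F$ is a $p$-th
power in $F_1$.

The canonical residue field of any field is separably closed or
non-henselian. For a $\Z_p$-field, the canonical valuation is nontrivial
exactly when the field is henselian, and ``henselian'' means the same as
``$p$-henselian''. The main theorem of Jahnke and Koenigsmann \cite{JK}
therefore gives:

\begin{thm}\label{Definable}
There is a formula in the language of rings, without parameters, which
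defines the canonical henselian valuation ring in every $\Z_p$-field of
characteristic different from $p$. In particular, such a field is henselian
if and only if its elementary extensions are.
\end{thm}

A henselian valued field is \emph{tame} if each of its finite extensions is
defectless, with separable residue extension and ramification index
invertible in the residue field. We need the following theorem of Kuhlmann
(\cite{Kuhlmann}, Theorem 1.4).

\begin{thm}\label{AKE}
Let $(F,v)$ be a tame field and $(K,w)$ a valued extension. Suppose that the
value group and the residue field of $v$ are existentially closed in those
of $w$, as an ordered group and as a field respectively. Then $F$ is
existentially closed in $K$. In particular, an $F$-variety with a $K$-point
has an $F$-point.
\end{thm}

\begin{lem}\label{Types}
Let $v$ be a henselian valuation on a $\Z_p$-field $F$, with residue field
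$\kappa$ and value group $\Gamma$.
\begin{itemize}
\item[(a)] If $\kappa$ is not separably closed, then $\kappa$ is a
$\Z_p$-field, $\Gamma$ is divisible and $(F,v)$ is tame.
\item[(b)] If $\kappa$ is separably closed and $\car\kappa\neq p$, then
$\kappa$ is algebraically closed and $(F,v)$ is tame. The group $\Gamma$ is
divisible by all primes other than $p$, and $\Gamma/p\Gamma$ has order $p$.
\end{itemize}
\end{lem}

\begin{proof}
In case (a), the absolute Galois group of $\kappa$ is a nontrivial quotient
of $\Z_p$. If it were finite, $\kappa$ would be real closed and $F$ would be
formally real. So the inertia group is trivial. Thus $\bar F/F$ is
unramified, which gives all three assertions.

In case (b), every finite extension of $F$ has $p$-power degree, hence degree
invertible in $\kappa$. This gives everything but the last assertion. By
Hensel's lemma the units are $p$-th powers, so
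$\Gamma/p\Gamma\cong F^\times/F^{\times p}$.
\end{proof}

Wild ramification can be removed by saturating and coarsening, a device
used by Jahnke and Kartas for perfectoid fields \cite{JKartas}.

\begin{lem}\label{Wild}
Let $F$ be a $\Z_p$-field of characteristic $0$ with a henselian valuation
$v$ of residue characteristic $p$. Some elementary extension of $F$ has a
nontrivial henselian valuation whose residue field is either algebraically
closed of characteristic $0$, or a $\Z_p$-field of characteristic $p$.
\end{lem}

\begin{proof}
We may assume that $(F,v)$ is $\aleph_1$-saturated. Let $v_0$ be the finest
coarsening of $v$ of residue characteristic $0$, and $v_p$ the coarsest one
of residue characteristic $p$. Both are henselian. Let $k$ and $\kappa$ be
their respective residue fields. If $k$ is algebraically closed, we take
$v_0$.

Otherwise $k$ is a $\Z_p$-field, on which $v_p$ induces a valuation of rank
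$1$. By saturation, this valued field is maximal, hence defectless, and its
value group is $\Z$ or $\mathbb{R}$ (\cite{AK}, Theorem 1.13). Recall that
$k^\times/k^{\times p}$ has order $p$. If there were a uniformizer $\pi$,
then $\pi$ and $1+\pi$ would be independent in this group. So the value
group is $\mathbb{R}$. If $\kappa$ were imperfect, the subquotient
$\kappa^\times/\kappa^{\times p}$ would be infinite. So $\kappa$ is perfect.
The extension of degree $p$ of $k$ therefore induces a separable extension
of degree $p$ of $\kappa$, and Lemma \ref{Types}(a) applies to $v_p$.
\end{proof}

\section{Construction of a henselian valuation}

In this section $F$ is a $\Z_p$-field of characteristic different from $p$.

A \emph{neighbourhood} $U$ consists of an affine $F$-scheme $W$ and an
\'etale morphism $\pi\colon W\to\A^1_F$ such that $0\in\pi(W(F))$. For a
field $E\supseteq F$ we put $U(E)=\pi(W(E))\subseteq E$. Fibre products of
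neighbourhoods give intersections of these sets. Since $F$ is large, $U(F)$
is infinite.

A \emph{cover} is a finite morphism $f\colon Z\to\PP^1_F$ from a smooth
projective curve, possibly disconnected. It has \emph{depth at least $m$} if
the residue field of every point of $Z$ above $0$ contains $F_m$. It may be
ramified above $0$.

The complement of a neighbourhood is covered by curves of arbitrary depth:

\begin{lem}\label{Complement}
Let $U$ be a neighbourhood and $m\geq1$. There is a cover
$f\colon Z\to\PP^1_F$ of depth at least $m$ such that $f(Z(F))$ contains all
but finitely many elements of $F\setminus U(F)$.
\end{lem}

\begin{proof}
Suppose first that $m=1$. Choose a dense open $B\subset\A^1_F$ over which
$\pi$ is finite. Let $Z^0\to B$ be the finite \'etale scheme whose points
above a $B$-scheme $T$ are the $F$-morphisms $W\times_{\A^1}T\to\Spec F_1$.
Let $Z$ be its smooth completion.

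If $x\in B(F)$ is not in $U(F)$, then no point of $\pi^{-1}(x)$ is rational.
All their residue fields therefore contain $F_1$, so $x$ lifts to $Z^0(F)$.

Let $z$ be a point of $Z$ above $0$, with completed local ring $R$. As $W$
has a rational point above $0$, Hensel's lemma lifts $\Spec R\to\A^1$ to
$W$. Thus $W\times_{\A^1}\Spec(\Frac R)$ has a section. It also has a
tautological morphism to $\Spec F_1$. So $F_1$ embeds in $\Frac R$, hence in
$F(z)$.

Now let $Z$ be a cover of depth at least $m\geq1$. Choose a rational
function $g$ on $Z$ whose value at each point $z$ above $0$ lies in
$F(z)^\times\setminus F(z)^{\times p}$. For $c$ in a set of representatives
of $F^\times/F^{\times p}$, let $Z_c\to Z$ be the smooth projective curve
obtained by extracting a $p$-th root of $cg$. Since $c$ is a $p$-th power in
$F_1\subseteq F(z)$, each point $z$ above $0$ is inert in $Z_c$. Thus $Z_c$
has depth at least $m+1$.

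Every rational point of $Z$ lifts to a rational point of some $Z_c$. Indeed,
if the order of $g$ at the point is prime to $p$, the point is totally
ramified in each $Z_c$. Otherwise it splits in the $Z_c$ for which the
leading coefficient of $cg$ is a $p$-th power. Replacing $Z$ by
$\coprod_cZ_c$ completes the induction.
\end{proof}

The next statement is the geometric part of the argument.

\begin{prop}\label{Product}
Suppose that there is a smooth projective separably rationally connected
variety $X$ over $F$ with $X(F)=\varnothing$. Then there is an integer $m$
with the following property. For every cover $f\colon Z\to\PP^1_F$ of depth
at least $m$, there is a neighbourhood $V$ such that
\[
f(z_1)f(z_2)\notin V(F)
\]
whenever $z_1,z_2\in Z(F)$ are not poles of $f$.
\end{prop}

\begin{proof}
Choose a closed point $P$ of $X$ and a closed immersion
$\iota\colon P\to\A^1_F$. Over $\bar F$ there is a very free rational curve
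through all the geometric points of $P$ (\cite{KollarBook}, IV.3.9). After
composing it with a suitable nonconstant self-map of $\PP^1$, we may assume
that it sends $\iota(a)$ to $a$ for each $a\in P(\bar F)$. It is defined
over some $F_m$ containing $F(P)$. We thus have an $F$-morphism
\[
r\colon\PP^1_F\times\Spec F_m\longrightarrow X,
\]
very free on each geometric component, such that
$r\circ(\iota\times\mathrm{id})$ is the projection of $P\times\Spec F_m$
onto $P\subset X$. This fixes $m$.

Let $f\colon Z\to\PP^1_F$ have depth at least $m$. Write $f=a/b$, where $a$
and $b$ are sections of a line bundle without common zero. The equation
\[
a(z_1)\,a(z_2)=\varepsilon\,b(z_1)\,b(z_2)
\]
defines a relative effective Cartier divisor
$\cC\subset Z\times Z\times\A^1$, flat and projective over $\A^1$. Let $D$
be the reduced fibre of $f$ above $0$. The reduced fibre of $\cC$ at
$\varepsilon=0$ is
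\[
C=(Z\times D)\cup(D\times Z),
\]
the union of two smooth curves which meet transversally along $D\times D$.

We first map $C$ to $X$. By the depth condition there are $F$-morphisms
$e\colon D\to P$ and $e'\colon D\to\Spec F_m$. Choose morphisms
$g_1\colon Z\to\PP^1$ and $g_2\colon D\times Z\to\PP^1$ such that
\[
g_1|_D=\iota\circ e,\qquad
g_2|_{D\times D}=\iota\circ e\circ\mathrm{pr}_1 .
\]
Their degrees on all geometric components can be made larger than any given
integer $N$: add a high power of a function which vanishes on the given
finite set and is nonconstant on each component. Put
\[
\varphi=r\circ(g_1\times e')\ \text{ on }Z\times D,\qquad
\varphi=r\circ(g_2,\,e'\circ\mathrm{pr}_1)\ \text{ on }D\times Z .
\]
Both maps restrict to $e\circ\mathrm{pr}_1$ on $D\times D$, so they define
an $F$-morphism $\varphi\colon C\to X$. On each geometric component of $C$,
the bundle $\varphi^*T_X$ is a sum of line bundles of degree at least $N$.

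Next we extend $\varphi$ to the whole fibre $\cC_0$. Let $\cI$ be the
nilpotent ideal of $C$ in $\cC_0$. Over $\bar F$, each of the finitely many
nonzero sheaves $\cI^j/\cI^{j+1}$, $j\geq0$, receives a map with finitely
supported cokernel from a direct sum of line bundles on the components of
$C$. These line bundles do not depend on $\varphi$. As $H^1$ is right exact
on a curve, for $N$ large we have
\[
H^1\bigl(C,\varphi^*T_X\otimes\cI^j/\cI^{j+1}\bigr)=0
\qquad\text{for all }j\geq0 .
\]
For $j\geq1$ these groups contain the successive obstructions to extending
$\varphi$. So $\varphi$ extends to an $F$-morphism
$\varphi_0\colon\cC_0\to X$, and the same vanishing gives
$H^1(\cC_0,\varphi_0^*T_X)=0$.

Consequently the scheme of morphisms from the fibres of $\cC$ to $X$ is
smooth over $\A^1$ at the rational point $[\varphi_0]$ (\cite{KollarBook},
II.1.7). An \'etale local section through this point gives a neighbourhood
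$V$ such that $\cC_\varepsilon$ admits an $F$-morphism to $X$ for each
$\varepsilon\in V(F)$. Such a fibre has no rational point. But $(z_1,z_2)$
is a rational point of the fibre at $\varepsilon=f(z_1)f(z_2)$.
\end{proof}

These two results are enough to produce the valuation.

\begin{hensthm}
Let $F$ be a $\Z_p$-field of characteristic different from $p$. If some
smooth projective separably rationally connected variety over $F$ has no
rational point, then $F$ is henselian.
\end{hensthm}

\begin{proof}
Let $E$ be an $|F|^+$-saturated elementary extension of $F$, and put
\[
\mu=\bigcap_U U(E),
\]
where $U$ runs over the neighbourhoods defined over $F$. Fix
$t\in F^\times\setminus F^{\times p}$. The set $\mu$ contains $0$ and no
other element of $F$. It has the following properties.

(1) \emph{$\mu\neq\{0\}$.} Any finite intersection of sets $U(F)$ is
infinite, so this follows from saturation.

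(2) \emph{$\mu$ is stable under the elements of $\mathrm{PGL}_2(F)$ which
fix $0$.} Indeed, a neighbourhood can be pulled back by such a
transformation, after removing its pole.

(3) \emph{If $h\in F(T)$ satisfies $h(0)=1$, then
$h(\mu)\subseteq E^{\times p}$.} Use the neighbourhood defined by
$y^p=h(x)$ away from the zeros and poles of $h$.

(4) \emph{No $x\in E^\times$ satisfies both $x\in\mu$ and $x^{-1}\in\mu$.}
Otherwise, by (3), both $(1+tx)/(1+x)$ and
\[
\frac{1+t^{-1}x^{-1}}{1+x^{-1}}=t^{-1}\,\frac{1+tx}{1+x}
\]
would lie in $E^{\times p}$, and so would $t$.

(5) \emph{If $x\notin\mu$ and $y\notin\mu$, then $xy\notin\mu$.} If $x$ or
$y$ lies in $F$, this follows from (2). Otherwise, choose $U$ such that
$x,y\notin U(E)$. Take $m$ as in Proposition \ref{Product}, then $Z$ as in
Lemma \ref{Complement}, then $V$ as in Proposition \ref{Product}. For these
fixed data, both conclusions are first-order statements with parameters in
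$F$, so they hold in $E$. Hence $x,y\in f(Z(E))$ and $xy\notin V(E)$.

Now put
\[
O=\{0\}\cup\{x\in E^\times : x^{-1}\notin\mu\}.
\]
This set contains $F$, and it is closed under multiplication by (5). For
each $x\in E^\times$ it contains $x$ or $x^{-1}$, by (4). It is stable under
$x\mapsto1+x$: if $u=(1+x)^{-1}$ lies in $\mu$, then so does
$x^{-1}=u/(1-u)$, by (2). It is therefore closed under addition, since for
nonzero $x,y\in O$ we may assume $x/y\in O$ and write $x+y=y(1+x/y)$. Thus
$O$ is a valuation ring of $E$. Its maximal ideal is $\mu$, so it is
nontrivial by (1).

Suppose that $O$ is not henselian. Its henselization is then a proper
algebraic extension of the $\Z_p$-field $E$, so it contains a $p$-th root of
$t$. The henselization has the same value group and residue field as $E$.
Hence $t\in E^{\times p}(1+\mu)$, and $t\in E^{\times p}$ by (3), which is
absurd. So $E$ is henselian, and $F$ is henselian by Theorem
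\ref{Definable}.
\end{proof}

\section{Euler characteristics over henselian fields}

Say that a projective scheme $Y$ over a field has property $\mathbf{E}$ if
some coherent sheaf on $Y$ has Euler characteristic prime to $p$. Call $Y$
\emph{minimal} if it is integral and has property $\mathbf{E}$, while no
proper closed subscheme of $Y$ has it. By d\'evissage, a scheme with
property $\mathbf{E}$ contains a minimal closed subscheme, and on a minimal
$Y$ every coherent sheaf $\cG$ satisfies
\begin{equation}\label{Rank}
\chi(Y,\cG)\equiv\operatorname{rank}(\cG)\,\chi(Y,\cO_Y)\pmod p .
\end{equation}
In particular $\chi(\cO_Y)$ is prime to $p$. By the Leray spectral sequence,
so is $\chi(\cO_{Y'})$ for any projective birational morphism $Y'\to Y$ with
$Y'$ integral.

Over a $\Z_p$-field, a minimal $Y$ is geometrically integral. Indeed, if
$Y'$ is its normalization, the degree of the field $H^0(Y',\cO_{Y'})$ is a
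power of $p$ which divides $\chi(\cO_{Y'})$.

\begin{lem}\label{Easy}
Let $Y$ be a projective scheme with property $\mathbf{E}$ over a
$\Z_p$-field $k$. Then $Y(k)\neq\varnothing$ in each of the following cases:
\begin{itemize}
\item[(i)] $\car k=p$;
\item[(ii)] $k$ is PAC;
\item[(iii)] $\dim Y\leq1$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $Y$ is minimal, hence geometrically integral. This
settles (ii), and also the case of dimension $0$.

For (i) we use the Frobenius morphism (compare \cite{Haution}). As $k$ is
perfect, the direct image of $\cO_Y$ under the absolute Frobenius has rank
$p^{\dim Y}$ and Euler characteristic $\chi(\cO_Y)$. By \eqref{Rank},
$\dim Y=0$.

For (iii), we may assume that $\car k\neq p$ and, after normalizing, that $Y$
is a smooth curve of genus $g$ with $g-1$ prime to $p$. If $p$ is odd, a
canonical divisor has degree prime to $p$. Let $p=2$. The theta
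characteristics of $Y_{\bar k}$ form an affine space over $\mathbb{F}_2$, on
which the parity of $h^0$ is a quadratic function with nondegenerate
associated bilinear form \cite{Mumford}. An affine transformation which
preserves such a function has a fixed point (\cite{Atiyah}, Lemma 5.1).
Applied to a topological generator of the Galois group, this gives an
invariant divisor class of odd degree $g-1$. That class contains a divisor
defined over $k$, because the Brauer group of $k$ is trivial.
\end{proof}

For the rest of this section, $F$ is a $\Z_p$-field and $v$ is a nontrivial
henselian valuation of $F$, with ring $O$, residue field $\kappa$ and value
group $\Gamma$. We let $X$ be a smooth projective $F$-variety satisfying
\begin{itemize}
\item[$(*)$] $X$ is a geometrically rational surface, or $\car F=0$ and $X$
is rationally connected.
\end{itemize}
Any projective $F$-scheme which receives a rational map from $X$ has
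property $\mathbf{E}$. Indeed, the map becomes a morphism on a smooth
projective $X'$ birational to $X$, and $\chi(\cO_{X'})=1$ is the alternating
sum of the Euler characteristics of the higher direct images of $\cO_{X'}$.

For a finite subset $S$ of $F(X)$, let $\cX_S\subseteq(\PP^1_O)^S$ be the
schematic closure of the $F(X)$-point with coordinates $(h)_{h\in S}$. The
closure of any closed subscheme of its generic fibre is flat over $O$, hence
finitely presented (\cite{RG}, I.3.4.7). The two fibres of this closure
therefore have structure sheaves with the same Euler characteristic. So
\emph{the special fibre of $\cX_S$ has property $\mathbf{E}$}.

\begin{prop}\label{Unramified}
Suppose that $\kappa$ is not separably closed and that the special fibre of
every $\cX_S$ has a $\kappa$-point. Then $X(F)\neq\varnothing$.
\end{prop}

\begin{proof}
Choose such a point $x_S$ for each $S$. On the set of finite subsets of
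$F(X)$, choose an ultrafilter which contains $\{S:h\in S\}$ for every $h$.
Let $\kappa^*$ be the corresponding ultrapower of $\kappa$. For $h\in F(X)$,
the $h$-coordinates of the $x_S$ define a point
$\lambda(h)\in\PP^1(\kappa^*)$.

The multihomogeneous equations which relate the coordinates $h$, $h'$,
$h+h'$, $hh'$ and $1/h$ hold on $\cX_S$ as soon as $S$ contains these
elements. Hence $\lambda$ is a place of $F(X)$ extending the place of $v$.
Let $w$ be its valuation.

The residue field of $w$ lies between $\kappa$ and $\kappa^*$, so $\kappa$
is existentially closed in it. By Lemma \ref{Types}(a), the field $(F,v)$ is
tame and $\Gamma$ is divisible. A nonzero divisible ordered abelian group is
existentially closed in every ordered extension. So Theorem \ref{AKE}
applies.
\end{proof}

\begin{prop}\label{Ramified}
Suppose that $\kappa$ is separably closed of characteristic different from
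$p$. Then $X(F)\neq\varnothing$.
\end{prop}

\begin{proof}
Coarsen $v$ by the largest divisible convex subgroup of $\Gamma$. The new
value group is still not divisible, so we remain in case (b) of Lemma
\ref{Types}. Now every nonzero convex subgroup $\Delta$ surjects onto
$\Gamma/p\Gamma$, so $\Gamma/\Delta$ is divisible.

It follows that $\Gamma$ is dense in $\Gamma\otimes\Q$. Indeed, let
$\delta>0$ lie in $\Gamma$ and let $\Delta$ be the convex subgroup which it
generates. Any element of $\Gamma\otimes\Q$ is congruent modulo $\Gamma$ to
an element of $\Delta\otimes\Q$, and the latter is within $\delta$ of an
integer multiple of $\delta$.

Write $F_1=F(\theta)$ with $\theta^p=t\in F$. Let $O_1$ be the valuation
ring of $F_1$, and let $\sigma$ generate $\operatorname{Gal}(F_1/F)$. For
each finite $\sigma$-stable subset $S$ of $F_1(X)$, form the scheme $\cX_S$
as before, but over $O_1$. Then $\sigma$ acts on $\cX_S$, and the action on
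the special fibre is $\kappa$-linear.

The generic fibre descends to a projective $F$-scheme which receives a
rational map from $X$. Let $Y$ be a minimal closed subscheme of it. The
closure of $Y_{F_1}$ in $\cX_S$ is stable under $\sigma$, and the structure
sheaf of its special fibre has Euler characteristic prime to $p$. Euler
characteristics are multiplicative in finite \'etale covers (\cite{Fulton},
Example 18.3.9). So $\sigma$ cannot act freely on this fibre, and it fixes a
$\kappa$-point $x_S$.

As in the preceding proof, the points $x_S$ define a place $\lambda$ of
$F_1(X)$. It satisfies $\lambda\circ\sigma=\lambda$. Let $w$ be the
valuation which it induces on $F(X)$, with value group $\Gamma'$. Suppose
that $v(t)=p\,w(g)$ for some $g\in F(X)$. Then $\lambda(\theta/g)$ is finite
and nonzero, whereas $\sigma$ multiplies $\theta/g$ by a primitive $p$-th
root of unity. This is impossible, as $\car\kappa\neq p$. Thus
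$v(t)\notin p\Gamma'$. By Lemma \ref{Types}(b), it follows that
$\Gamma'/\Gamma$ is torsion-free.

To apply Theorem \ref{AKE}, it remains to see that $\Gamma$ is existentially
closed in $\Gamma'$. Consider a finite system of linear equations and strict
inequalities, with integer coefficients and constants in $\Gamma$, which is
solvable in $\Gamma'$. Since $\Gamma'/\Gamma$ is torsion-free, the equations
have a solution in $\Gamma$. Using the Smith normal form, we can eliminate
them. The remaining strict inequalities are solvable in $\Gamma'$, hence in
$\Gamma\otimes\Q$, hence in $\Gamma$ by density.
\end{proof}

\section{Rational surfaces and rationally connected varieties}

We keep the notation of Section 4. It remains to find points on the special
fibres of the $\cX_S$ when the residue field is not henselian.

\begin{prop}\label{Special}
Suppose that $\kappa$ is a non-henselian $\Z_p$-field of characteristic
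different from $p$. If $\car\kappa=0$ or $\dim X=2$, then the special fibre
of every $\cX_S$ has a $\kappa$-point.
\end{prop}

\begin{proof}
We first reduce to a discrete valuation ring. Let $A_0$ be the intersection
of $O$ with the prime field. It is $\Q$, $\Z_{(\ell)}$ or $\mathbb{F}_\ell$,
with $\ell\neq p$. Choose a finitely generated $A_0$-algebra $A\subset O$,
with fraction field $K$, so large that the following conditions hold.
\begin{itemize}
\item The centre $\mathfrak p$ of $v$ on $A$ is nonzero.
\item The scheme $\cX_S$ comes from a projective $A$-scheme $\cY$. The
variety $X$ and its rational map to $\cX_S$ come from a smooth projective
$K$-variety $X_K$ and a rational map $X_K\dashrightarrow\cY_K$.
\item If $X$ is a surface, $X_K$ becomes rational over a Galois extension of
$K$ of $p$-power degree.
\end{itemize}
The last condition can be met because $X$ is rational over some $F_m$. All
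three persist when $A$ is enlarged.

There is a projective alteration $B\to\Spec A$ of degree prime to $p$, with
$B$ regular. This is Hironaka's theorem if $A_0=\Q$, and otherwise a theorem
of Gabber, in the form given by Temkin (\cite{Temkin}, Theorem 1.2.5). Every
finite extension of $F$ has $p$-power degree, so the function field of $B$
embeds in $F$ over $K$. By properness, $\Spec O$ then maps to $B$. Replacing
$\Spec A$ by an affine open subset of $B$, we may assume that $A$ is
regular.

Let $R$ be the local ring at the generic point of the exceptional divisor of
the blow-up of the closed point of $\Spec A_{\mathfrak p}$. It is a discrete
valuation ring, and its residue field is purely transcendental over
$k(\mathfrak p)\subseteq\kappa$. This residue field embeds, over
$k(\mathfrak p)$, in an elementary extension $k$ of $\kappa$. By Theorem
\ref{Definable}, $k$ is a non-henselian $\Z_p$-field. It is enough to find a
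$k$-point on the special fibre of $\cY_R$. Such a point is a $k$-point of
the special fibre of $\cX_S$, which then has a $\kappa$-point.

\smallskip
\emph{Characteristic $0$.} Here $R$ is a local ring of a smooth curve over a
field of characteristic $0$. Choose a flat projective $R$-scheme which maps
to $\cY_R$ and whose generic fibre is smooth and birational to $X_K$. By the
theorem of Hogadi and Xu (\cite{HX}, Theorem 1.2), its special fibre
contains a geometrically integral rationally connected subvariety defined
over the residue field of $R$. A resolution of this subvariety has a
$k$-point by Theorem \ref{Hensel}.

\smallskip
\emph{Surfaces.} Extend $R$ to a complete discrete valuation ring $R'$ with
residue field $k$ and fraction field $K'$. Choose a normal flat projective
$R'$-scheme $\cY'$ which maps to $\cY_{R'}$ and whose generic fibre is
smooth and birational to $X_{K'}$. The structure sheaf of its special fibre
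has Euler characteristic $1$, so this fibre contains a minimal subscheme
$Y$. If $\dim Y\leq1$, we conclude by Lemma \ref{Easy}(iii).

Otherwise $k(Y)$ is the residue field of a discrete valuation of $K'(X)$.
Let $K''/K'$ be a Galois extension of $p$-power degree such that
$K''(X)=K''(x,y)$. Extend the valuation to $K''(x,y)$, and let $L$ be its
residue field. The extension $L/k(Y)$ has $p$-power degree, so it is
separable. The field $L$ has transcendence degree $2$ over $k$, so it is
transcendental over the residue field of $K''(x)$. By the ruled residue
theorem \cite{Ohm}, it is a rational function field in one variable over a
finite extension of that residue field.

A smooth projective model $\tilde Y\to Y$ is therefore geometrically
separably uniruled. By the classification of surfaces, it is geometrically
birational to the product of $\PP^1$ and a curve, of genus $g$ say. As $Y$
is minimal, $1-g=\chi(\cO_{\tilde Y})$ is prime to $p$.

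If $g=0$, then $\tilde Y$ has a $k$-point by Theorem \ref{Hensel}. If $g>0$,
the ruling is unique, so it descends to a morphism from $\tilde Y$ to a
smooth projective $k$-curve of genus $g$. This curve has a rational point by
Lemma \ref{Easy}(iii), hence infinitely many because $k$ is large. The fibre
over a general such point is a smooth conic, and it has a rational point
because the Brauer group of $k$ is trivial.
\end{proof}

We now put the cases together.

\begin{prop}\label{Summary}
Let $F$ be a $\Z_p$-field with canonical residue field $\kappa$, and let $X$
satisfy $(*)$. If $X(F)=\varnothing$, then $\dim X\neq2$, the characteristic
of $\kappa$ is neither $0$ nor $p$, and $\kappa$ is not PAC.
\end{prop}

\begin{proof}
By Lemma \ref{Easy}(i), $\car F\neq p$. By Theorem \ref{Hensel}, the
canonical henselian valuation of $F$ is nontrivial.

Suppose that $\car\kappa=p$. Pass to the elementary extension and the
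valuation given by Lemma \ref{Wild}; there $X$ still has no point. If the
residue field is algebraically closed of characteristic $0$, this
contradicts Proposition \ref{Ramified}. If it is a $\Z_p$-field of
characteristic $p$, it contradicts Lemma \ref{Easy}(i) and Proposition
\ref{Unramified}.

So $\car\kappa\neq p$. By Proposition \ref{Ramified}, $\kappa$ is not
separably closed. It is therefore a non-henselian $\Z_p$-field. By
Proposition \ref{Unramified}, the special fibre of some $\cX_S$ has no
$\kappa$-point. Lemma \ref{Easy}(ii) shows that $\kappa$ is not PAC, and
Proposition \ref{Special} shows that $\car\kappa\neq0$ and $\dim X\neq2$.
\end{proof}

This contains the theorem in arbitrary dimension:

\begin{rcthm}
Let $F$ be a $\Z_p$-field of characteristic $0$. Suppose that its canonical
residue field has characteristic $0$ or $p$, or is PAC. Then every smooth
projective rationally connected variety over $F$ has a rational point.
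\end{rcthm}

The theorem on surfaces follows by letting $p$ vary.

\begin{surfthm}
Let $F$ be a perfect field whose absolute Galois group is procyclic and
torsion-free. Every smooth projective geometrically rational surface over
$F$ has a zero-cycle of degree $1$.

In particular, every smooth cubic surface over $F$ has a rational point.
\end{surfthm}

\begin{proof}
For a prime $p$, let $F^{(p)}$ be the fixed field of the pro-$p$ Sylow
subgroup of the Galois group. It is algebraically closed or a $\Z_p$-field.
By Proposition \ref{Summary}, the surface has an $F^{(p)}$-point, hence a
closed point of degree prime to $p$. The degrees of its closed points are
thus coprime. Finally, over any field, a smooth cubic surface with a
zero-cycle of degree $1$ has a rational point (Alexeev and Schreieder
\cite{AS}, Theorem 5.3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Arithmetic}]
Suppose that $F^{(p)}$ is not algebraically closed. Its canonical residue
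field is infinite, and it is algebraic over the residue field of a valuation
of $F$. If it has positive characteristic, it is therefore PAC, since
algebraic extensions of PAC fields and infinite algebraic extensions of
finite fields are PAC \cite{FJ}. By Theorem \ref{AllDim}, every smooth
projective rationally connected variety over $F^{(p)}$ has a point. A field
of characteristic $0$ with this property is $C_1$ (\cite{HX}, Corollary
1.5). We conclude by letting $p$ vary as above.
\end{proof}

\textbf{Remarks.}
\par\nobreak
(1) For hypersurfaces of given degree $d\leq n$ in $\PP^n$, only finitely
many residue characteristics can give exceptions to the conclusion of
Theorem \ref{AllDim}. Otherwise there would be a prime $p$ dividing $d$ and
a sequence of $\Z_p$-fields of characteristic $0$, each with such a
hypersurface without points, whose canonical residue characteristics tend to
infinity. By Theorem \ref{Definable}, a nonprincipal ultraproduct of these
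fields has canonical residue characteristic $0$. It is then $C_1$, a
contradiction.

\medskip
(2) The case left open comes from a single step. In Proposition
\ref{Special}, we have no substitute for the theorem of Hogadi and Xu in
mixed characteristic and dimension at least $3$.

\medskip
(3) Torsion in the Galois group has to be excluded, as the real conic
without points shows. In Corollary \ref{Arithmetic}, the conclusion concerns
zero-cycles because the argument treats the Sylow subgroups separately; for
quasi-finite fields in general, Ax's examples show that rational points need
not exist.

\end{document}
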